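\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{defns}[equation]{Definitions}
\newtheorem{notation}[equation]{Notation}
\newtheorem{eg}[equation]{Example}
\newtheorem{rems}[equation]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Adm}{\mathcal{A}}
\newcommand{\Mat}{\mathcal{M}}
\newcommand{\Nul}{\mathcal{I}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Group rings of piecewise analytic groups]
{Group rings of piecewise analytic groups on the line embed in division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
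We show that if $G$ is a group of piecewise real-analytic, increasing homeomorphisms of the line, then the group ring of~$G$ over any field embeds in a division ring. This solves Malcev's problem for a class of left-orderable groups that contains the lift of Thompson's group~$T$ and the finitely generated simple groups of Hyde--Lodha and Matte~Bon--Triestino. The division ring is obtained by continuing Malcev--Neumann series along a path in the space of left-invariant orders.
\end{abstract}


\maketitle

\section{Introduction} \label{IntroSect}

The group ring of a left-orderable group over a field has no zero divisors. This paper concerns A.\,I.\,Malcev's question whether it must embed in a division ring \cite[Problem~1.6]{Kourovka}. (Section~\ref{DefnsSect} recalls the ring-theoretic terminology.)

The answer is known to be positive for bi-orderable groups \cite{Malcev, Neumann}, for amenable groups \cite{Tamari}, and, in characteristic zero, for locally indicable groups \cite{JLA}. The groups in the first two classes are also locally indicable. (For amenable groups, this is proved in \cite{Morris}, and P.\,Linnell and D.\,W.\,Morris \cite{LM} showed that a locally invariant order suffices.) In positive characteristic, the question is open even for locally indicable groups; see \cite{FN} for a recent list of known cases.

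A countable group is left-orderable exactly when it acts faithfully on the line by increasing homeomorphisms. We answer Malcev's question, in every characteristic, whenever there is such an action in which the supports of the elements do not oscillate infinitely often.

\begin{defn}
Let $G$ be a group of increasing homeomorphisms of~$\R$. A \emph{bump} of $g \in G$ is a connected component of $\{\, x \in \R \mid gx \neq x \,\}$. We call $G$ \emph{tame} if, for each $g \in G$, every bounded interval meets only finitely many bumps of~$g$.
\end{defn}

\begin{thm} \label{Main}
If
\begin{itemize}
\item $G$ is a tame group of homeomorphisms of\/~$\R$, and
\item $E$ is a division ring,
\end{itemize}
then every crossed product $E * G$ embeds in a division ring. In fact, $E * G$ has a Linnell division ring.
\end{thm}

An increasing homeomorphism of~$\R$ is \emph{piecewise analytic} if there is a closed, discrete set of breakpoints, such that its restriction to the closure of each complementary interval extends to a real-analytic diffeomorphism of a neighborhood. Infinitely many breakpoints are allowed.

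\begin{cor} \label{Analytic}
Let $K$ be a field, and let $G$ be a group of piecewise analytic homeomorphisms of\/~$\R$. Then $K[G]$ embeds in a division ring. Therefore, every one-sided inverse of a square matrix over $K[G]$ is two-sided.
\end{cor}

\begin{eg}
The corollary applies to:
\begin{enumerate}
\item the groups of all increasing homeomorphisms of~$\R$ that are piecewise linear, that are piecewise projective, or that are real-analytic diffeomorphisms;
\item the group of all lifts to~$\R$ of the elements of Thompson's group~$T$; and
\item the finitely generated, simple, left-orderable groups of \cite{HL1} and~\cite{MBT}, and the finitely presented ones of~\cite{HL2}.
\end{enumerate}
The groups in~(3) have no locally indicable subgroup of finite index.
\end{eg}

Because the theorem is about crossed products, the action need not be faithful:

\begin{cor} \label{Kernel}
Let $K$ be a field, and let $N$ be a normal subgroup of a group~$\Gamma$, such that $\Gamma/N$ is isomorphic to a tame group. Then $K[\Gamma]$ embeds in a division ring if either
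\begin{itemize}
\item $N$ is amenable and has a locally invariant order, or
\item $N$ is bi-orderable, or
\item $N$ is locally indicable and $K$ has characteristic zero.
\end{itemize}
\end{cor}

\begin{rems} \
\begin{enumerate}
\item The closest earlier work is by N.\,I.\,Dubrovin \cite{Dub87, Dub93}, who introduced series with well-ordered support for left-ordered groups, and proved that the group ring of the universal cover of $\SL(2,\R)$ embeds in a division ring. Our method of inverting a series with a known leading term is his. His embedding criterion assumes that the group rings of the stabilizers of cuts are Ore domains, which forces these stabilizers to be amenable \cite{BK}. It also assumes that the normalizer of the positive cone is cofinal. We need neither assumption. (In Corollary~\ref{Analytic}, stabilizers can contain nonabelian free groups.) J.\,Gr\"ater \cite{Grater} developed Dubrovin's method for Conradian orders.
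\item As in \cite{Morris, LM}, we use the idea of \'E.\,Ghys and A.\,S.\,Sikora \cite{Sikora} that one should let the order vary. Each point of the line provides an order, and we expand a rational expression with respect to all of these at once. When the point crosses a fixed point of~$u$, the expansion of $(1-u)^{-1}$ may change from $1 + u + u^2 + \cdots$ to $-u^{-1} - u^{-2} - \cdots$. A theorem of I.\,Hughes specifies how every such change should be made. The main step (Proposition~\ref{Leading}) is a principle of unique continuation for the families of series that obey this rule.
\item We do not solve Malcev's problem for all left-orderable groups. Remarks~\ref{FinalRems} describe the limits of the method.
\end{enumerate}
\end{rems}

The paper is organized as follows.
Section~\ref{PrelimSect} states the results that we quote and constructs the orders.
Section~\ref{SeriesSect} builds a ring of series in which the order varies.
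Section~\ref{ContSect} establishes unique continuation.
Section~\ref{MainPfSect} proves Theorem~\ref{Main}.
Section~\ref{CorPfSect} deduces the two corollaries.

\section{Preliminaries} \label{PrelimSect}

\subsection{Crossed products and division rings} \label{DefnsSect}

\begin{defns}[{cf.\ \cite{Hughes, Grater, JL}}]
Let $G$ be a group, with identity element~$e$.
\begin{itemize}
\item A \emph{crossed product} $E * G$ is a graded ring $R = \bigoplus_{g \in G} R_g$, such that $R_e = E$ is a division ring and each $R_g$ contains a unit. Then every nonzero homogeneous element is a unit. For a subgroup~$H$, we let $R_H = \bigoplus_{h \in H} R_h$.
\item Let $D$ be a division ring that contains~$R$ and is generated by it, and let $D_H$ be the division subring generated by~$R_H$. We say $D$ is a \emph{Linnell division ring} for~$R$ if, for every subgroup~$H$, nonzero homogeneous elements whose degrees lie in distinct cosets $Hg$ are left linearly independent over~$D_H$.
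\item $G$ is \emph{locally indicable} if each of its nontrivial, finitely generated subgroups maps onto~$\mathbb{Z}$.
\item For locally indicable~$G$, we say $D$ is \emph{Hughes-free} if the powers of a nonzero element of~$R_t$ are left linearly independent over~$D_N$, whenever $H$ is a finitely generated subgroup, $N$ is normal in~$H$, and $H/N$ is an infinite cyclic group generated by~$tN$.
\end{itemize}
\end{defns}

Clearly, a Linnell division ring for a locally indicable group is Hughes-free. The proof of Theorem~\ref{Main} quotes only two results about division rings.

\begin{thm}[{Malcev \cite{Malcev}, Neumann \cite{Neumann}}] \label{MN}
Let $R = E * H$, and let $<$ be a bi-invariant total order on~$H$. Then the formal sums $\sum_{h \in H} r_h$, with $r_h \in R_h$ and with well-ordered support, form a division ring under convolution.
\end{thm}

\begin{thm}[{Hughes \cite{Hughes}, see also \cite{DHS}}] \label{HughesThm}
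If $H$ is locally indicable, then any two Hughes-free division rings for $E * H$ are isomorphic, by a map that is the identity on $E * H$.
\end{thm}

In the situation of Theorem~\ref{MN}, let $D(R,<)$ be the division subring generated by~$R$.

\begin{cor} \label{TwoOrders}
If $<$ and $<'$ are bi-invariant total orders on~$H$, then there is a unique isomorphism $D(R,<) \to D(R,<')$ that is the identity on~$R$.
\end{cor}

\begin{proof}
Bi-orderable groups are locally indicable. The sums supported on any given subgroup form a division subring, so $D(R,<)$ and $D(R,<')$ are Linnell division rings. Hence Theorem~\ref{HughesThm} applies. Uniqueness holds because the set on which two isomorphisms agree is a division subring.
\end{proof}

\subsection{A path in the space of left-invariant orders}

We will need two orders for each point of the line, one for each side.

\begin{notation}
Let $X = \{\, x^-, x^+ \mid x \in \R \,\}$. We say that $x^-$ and $x^+$ lie \emph{over}~$x$.
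\begin{itemize}
\item $X$ is ordered so that $x^- < x^+ < y^-$ whenever $x < y$. An increasing homeomorphism~$g$ of~$\R$ acts on~$X$ by $g(x^\pm) = (gx)^\pm$.
\item We write $\xi_n \to x^-$ if $\xi_n$ lies over $x_n < x$ and $x_n \to x$. The notation $\xi_n \to x^+$ is defined similarly, with $x_n > x$.
\item A function~$\varphi$ on~$X$ is \emph{locally constant at~$\xi$} if $\xi_n \to \xi$ implies $\varphi(\xi_n) = \varphi(\xi)$ for all large~$n$. It \emph{jumps at~$x$} if $\varphi(x^-) \neq \varphi(x^+)$.
\end{itemize}
\end{notation}

Suppose $\varphi$ is locally constant at every point. Over a bounded interval, it has only finitely many jumps and finitely many values. If it has no jumps in $(s,t)$, then, since intervals are connected, it is constant on $[s^+,t^-]$.

\begin{lem} \label{Orders}
If $G$ is tame, then there are total orders $<_\xi$ on~$G$, for $\xi \in X$, such that, for all $a,b,c \in G$:
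\begin{enumerate}
\item[(O1)] $a <_\xi b$ if and only if $ca <_\xi cb$;
\item[(O2)] $a <_{c\xi} b$ if and only if $ac <_\xi bc$;
\item[(O3)] if $a \le_\xi b$, then $a\xi \le b\xi$; and
\item[(O4)] the truth value of $a <_\xi b$ is a locally constant function of~$\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
We adapt the classical way of ordering piecewise linear maps \cite{Chehata}. Say that a bump $(s,t)$ is \emph{ahead} of~$x^+$ if $t > x$, and is ahead of~$x^-$ if $t \ge x$. Given $g \neq e$ and $\xi \in X$, take the leftmost bump of~$g$ that is ahead of~$\xi$. If no bump is ahead of~$\xi$, take the rightmost bump of~$g$. (These exist by tameness.) Put $g$ in~$P_\xi$ if $g$ moves the points of this bump upward.

Exactly one of $g$ and~$g^{-1}$ is in~$P_\xi$. Also, we have $c P_\xi c^{-1} = P_{c\xi}$, and $g\xi > \xi$ implies $g \in P_\xi$. By tameness, membership of~$g$ in~$P_\xi$ is locally constant in~$\xi$. So the lemma follows by letting $a <_\xi b$ mean $a^{-1}b \in P_\xi$, once we know that $P_\xi$ is closed under multiplication. By local constancy, it suffices to check this for $\xi = x^+$.

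Let $g,h \in P_{x^+}$. Suppose at least one of them moves a point of $(x,\infty)$, and let $s$ be the infimum of the points of $(x,\infty)$ that are moved by $g$ or~$h$. On a short interval $(s,s+\epsilon)$, each of $g$ and~$h$ either is the identity or moves every point upward, and they are not both the identity. For $t$ in this interval, we have $ght \ge gt \ge t$, and one of the inequalities is strict. Since $gh$ fixes every point of $(x,s)$, this shows $gh \in P_{x^+}$. If neither $g$ nor~$h$ moves a point of $(x,\infty)$, use the interval $(s-\epsilon,s)$ instead, where $s$ is the supremum of the points that they move.
\end{proof}

\section{Series with a varying order} \label{SeriesSect}

In Sections \ref{SeriesSect}--\ref{MainPfSect}, we fix a tame group~$G$, the orders of Lemma~\ref{Orders}, and a crossed product $R = E * G$. We begin with a substitute for well-ordered sets.

\begin{defns} \
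\begin{itemize}
\item An \emph{arrow} is a pair $(g,\xi) \in G \times X$. It has \emph{label}~$g$, \emph{source}~$\xi$, and \emph{target}~$g\xi$. It is \emph{positive} if $e <_\xi g$. Arrows are multiplied by the rule $(a,b\xi)(b,\xi) = (ab,\xi)$.
\item We also say that a pair $(x,y) \in \R^2$ has source~$x$ and target~$y$. For a set~$W$ of arrows, let $\overline W$ be the set of pairs $(x,gx)$, such that $(g,x^-)$ or $(g,x^+)$ is in~$W$.
\item A sequence of arrows (or of pairs) is \emph{confined} if its sources are bounded below and its targets are bounded above.
\item A set of arrows is \emph{narrow} if every confined sequence $(g_n,\xi_n)$ in it has a subsequence along which
\begin{equation} \label{Good}
g_m \le_{\xi_n} g_n \quad \text{for all $m < n$.}
\end{equation}
\item A subset of~$\R^2$ is \emph{thin} if every confined sequence in it has a subsequence whose sources are nonincreasing and whose targets are nondecreasing.
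\end{itemize}
\end{defns}

Both narrowness and thinness pass to subsets and to finite unions. By~(O3), condition~\eqref{Good} implies
\begin{equation} \label{GoodReal}
g_m \xi_n \le g_n \xi_n \quad \text{for all $m < n$.}
\end{equation}

\begin{lem} \label{Proper}
Consider a sequence in a narrow set or in a thin set. If its sources are bounded below, then so are its targets. If its targets are bounded above, then so are its sources.
\end{lem}

\begin{proof}
Otherwise, there is a confined sequence whose targets tend to~$-\infty$ or whose sources tend to~$+\infty$. This is obviously impossible in a thin set. In a narrow set, it contradicts~\eqref{GoodReal}, with $m$ fixed and $n \to \infty$.
\end{proof}

\begin{lem} \label{Products}
Let $V$ and $W$ be narrow, and let $J$ be thin. Then:
\begin{enumerate}
\item \label{Products-narrow} The set $VW$ of products is narrow.
\item \label{Products-finite} For $g \in G$ and any bounded subset~$B$ of~$X$, there are only finitely many $b \in G$, such that $(gb^{-1},b\xi) \in V$ and $(b,\xi) \in W$ for some $\xi \in B$.
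\item \label{Products-thin} The composite of the relations $J$ and~$\overline W$, in either order, is thin.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a confined sequence of products $(a_n,b_n\xi_n)(b_n,\xi_n)$. By Lemma~\ref{Proper}, the middle points $b_n\xi_n$ are bounded, so both sequences of factors are confined. Pass to a subsequence along which both satisfy~\eqref{Good}. Then (O1) and~(O2) give
$$ a_m b_m \le_{\xi_n} a_m b_n \le_{\xi_n} a_n b_n \quad \text{for $m < n$.} $$
This proves~(\ref{Products-narrow}). If $a_n b_n = g$ for all~$n$, it also shows $b_m = b_n$, which proves~(\ref{Products-finite}).

(\ref{Products-thin}) Let $(x_n,z_n)$ be a confined sequence in the composite, with middle points~$y_n$. Again, both sequences of factors are confined.

Suppose $(x_n,y_n) \in J$, and $z_n = g_n y_n$ comes from an arrow in~$W$. Along a subsequence, $x_n$ is nonincreasing, $y_n$ is nondecreasing, and $z_m = g_m y_m \le g_m y_n \le g_n y_n = z_n$ for $m < n$.

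Suppose, instead, that $y_n = g_n x_n$ comes from an arrow in~$W$, and $(y_n,z_n) \in J$. Along a subsequence, $y_n$ is nonincreasing, $z_n$ is nondecreasing, and $g_m x_n \le g_n x_n = y_n \le y_m = g_m x_m$ for $m < n$. So $x_n \le x_m$.
\end{proof}

A \emph{word} in~$W$ is a finite sequence of arrows of~$W$ that can be multiplied. Its \emph{spelling} is its sequence of labels, and its \emph{value} $[w] \in G$ is the product of these labels. We allow an empty word, of value~$e$, with any source. Let $W^*$ be the set of arrows that are products of words in~$W$.

The next result extends Neumann's lemma. Following Higman \cite{Higman}, we treat it as a statement about words, and we use the minimal bad sequence argument of Nash-Williams \cite{NW}.

\begin{lem} \label{Words}
Let $W$ be a narrow set of positive arrows. Then $W^*$ is narrow. Furthermore, the words that have a given value, and whose sources are in a given bounded set, have only finitely many spellings.
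\end{lem}

\begin{proof}
For words $v$ and~$w$, where $w$ has source~$\xi$, write $v \preceq w$ if either $[v] <_\xi [w]$ or the two words have the same spelling. Since the arrows are positive, (O2) shows that multiplying a word with source~$\xi$ on the left by an arrow of~$W$ strictly increases its value in the order~$<_\xi$. In particular, an empty word is $\preceq$ every word.

Fix $\alpha,\beta \in X$, and consider only words with source $\ge \alpha$ and target $\le \beta$. By~(O3), all of their arrows have source and target in $[\alpha,\beta]$. Call an infinite sequence $w_1,w_2,\ldots$ of such words \emph{bad} if there are no $m < n$ with $w_m \preceq w_n$. We claim there is no bad sequence.

If there is one, choose it inductively, with each $w_n$ as short as possible, subject to $w_1,\ldots,w_n$ being the start of a bad sequence. No $w_n$ is empty, so we may write $w_n = (a_n,\eta_n)\,u_n$, where $(a_n,\eta_n) \in W$ and $u_n$ is a shorter word. Choose $n_1 < n_2 < \cdots$ so that the arrows $(a_{n_i},\eta_{n_i})$ satisfy~\eqref{Good}. By minimality, the sequence
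$$ w_1, \ldots, w_{n_1 - 1}, u_{n_1}, u_{n_2}, \ldots $$
is not bad. This leaves two possibilities.
\begin{itemize}
\item We have $w_m \preceq u_n$, with $m < n_1$ and $n = n_j$. Then $w_m \preceq w_n$.
\item We have $u_m \preceq u_n$, with $m = n_i < n = n_j$. If $\xi$ is the source of~$w_n$, then
$$ [w_m] = a_m [u_m] \le_\xi a_m [u_n] \le_\xi a_n [u_n] = [w_n] . $$
If both inequalities are equalities, then $u_m$ and~$u_n$ have the same spelling, and $a_m = a_n$. So $w_m \preceq w_n$.
\end{itemize}
Each of these is a contradiction, so the claim is proved.

By Ramsey's Theorem, every confined sequence of words now has a subsequence in which $w_m \preceq w_n$ for all $m < n$. Thus $W^*$ is narrow. The final assertion holds because a sequence of words with equal values and distinct spellings would be bad.
\end{proof}

\begin{defns}
A \emph{series} is a function~$T$ on $G \times X$, such that $T(g,\xi) \in R_g$.
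\begin{itemize}
\item Its \emph{column} at~$\xi$ is the formal sum $\sum_g T(g,\xi)$.
\item Its \emph{support} $\supp T$ is the set of arrows at which it is nonzero.
\item Its \emph{jump set} is $J(T) = \{\, (x,gx) \mid T(g,x^-) \neq T(g,x^+) \,\}$.
\item $T$ is \emph{admissible} if every coefficient $T(g,\cdot)$ is locally constant, $\supp T$ is narrow, and $J(T)$ is thin.
\end{itemize}
Let $\Adm$ be the set of admissible series. We identify each $r \in R$ with the series whose columns all equal~$r$.
\end{defns}

\begin{prop} \label{Ring}
$\Adm$ is a ring that contains~$R$, under the product
$$ (ST)(g,\xi) = \sum_{ab = g} S(a,b\xi) \, T(b,\xi) . $$
If $N \in \Adm$ is supported on positive arrows, then $1 - N$ is invertible in~$\Adm$.
\end{prop}

\begin{proof}
Elements of~$R$ are admissible, because a set of arrows with finitely many labels is narrow. Sums of admissible series are obviously admissible.

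Let $S,T \in \Adm$. By Lemma~\ref{Products}(\ref{Products-finite}), only finitely many terms contribute to $(ST)(g,\cdot)$ on any bounded set, so this coefficient is defined and locally constant. The support of $ST$ is narrow, by Lemma~\ref{Products}(\ref{Products-narrow}). If $(ST)(g,\cdot)$ jumps at~$x$, then so does one of its terms. One factor of this term jumps, and both factors are nonzero on at least one side of~$x$. Hence $(x,gx)$ belongs to a composite of $J(T)$ with $\overline{\supp S}$, or of $\overline{\supp T}$ with $J(S)$. So $J(ST)$ is thin, by Lemma~\ref{Products}(\ref{Products-thin}). The ring axioms follow by rearranging finite sums.

Now let $W = \supp N$ and $U = \sum_{k \ge 0} N^k$. Thus $U(g,\xi)$ is the sum of the terms
$$ N(a_k, a_{k-1} \cdots a_1 \xi) \cdots N(a_2,a_1\xi) \, N(a_1,\xi), \quad \text{for $a_k \cdots a_1 = g$.} $$
By Lemma~\ref{Words}, only finitely many terms contribute on any bounded set, and $\supp U \subseteq W^*$ is narrow. As above, $J(U)$ is contained in the composite of $\overline{W^*}$, $J(N)$, and $\overline{W^*}$, so it is thin. Therefore $U \in \Adm$, and $(1-N)U = U(1-N) = 1$.
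\end{proof}

\section{Unique continuation} \label{ContSect}

The ring~$\Adm$ has many idempotents, such as the series $1_c$ whose column at~$\xi$ is $1$ if $\xi \ge c^+$, and is $0$ otherwise. We eliminate them by requiring the column at~$x^-$ to determine the column at~$x^+$.

\begin{notation}
For $x,y \in \R$, let $G_{y,x} = \{\, g \in G \mid gx = y \,\}$ and $G_x = G_{x,x}$. By (O1) and~(O2), the orders $<_{x^-}$ and~$<_{x^+}$ are bi-invariant on~$G_x$. So Corollary~\ref{TwoOrders} provides an isomorphism
$$ \theta_x \colon D_x^- \to D_x^+, \quad \text{where $D_x^\pm = D(R_{G_x}, <_{x^\pm})$.} $$
\end{notation}

Let $u$ be a nonzero homogeneous element whose degree is in $G_{y,x}$. By (O1) and~(O2), conjugation by~$u$ carries the Malcev--Neumann ring of $(G_x, <_{x^\pm})$ onto that of $(G_y, <_{y^\pm})$, and carries $D_x^\pm$ onto~$D_y^\pm$. The uniqueness in Corollary~\ref{TwoOrders} gives
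\begin{equation} \label{Conj}
\theta_y(u d u^{-1}) = u \, \theta_x(d) \, u^{-1} \quad \text{for $d \in D_x^-$.}
\end{equation}

\begin{defn}
A pair $(s^-,s^+)$ of formal sums supported on $G_{y,x}$ \emph{matches} if $s^- = ud$ and $s^+ = u\,\theta_x(d)$, for some $d \in D_x^-$. This does not depend on the choice of~$u$, because $\theta_x$ is the identity on $R_{G_x}$. (If $G_{y,x}$ is empty, we agree that $(0,0)$ matches.)
\end{defn}

\begin{lem} \label{MatchOps}
Sums of matching pairs on $G_{y,x}$ match. The product of matching pairs on $G_{z,y}$ and $G_{y,x}$ is a matching pair on $G_{z,x}$. If one member of a matching pair on $G_{y,x}$ is nonzero, then so is the other, and their inverses are a matching pair on $G_{x,y}$.
\end{lem}

\begin{proof}
Since $\theta_x$ is an isomorphism of division rings, this follows from~\eqref{Conj} and the identities $(vd')(ud) = vu \, (u^{-1}d'u) \, d$ and $(ud)^{-1} = u^{-1} (u d^{-1} u^{-1})$.
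\end{proof}

For $T \in \Adm$ and $x,y \in \R$, let
$$ T^\pm_{y,x} = \sum_{g \in G_{y,x}} T(g,x^\pm) . $$

\begin{lem} \label{Blocks}
Let $S,T \in \Adm$ and $x,z \in \R$. Then:
\begin{enumerate}
\item \label{Blocks-col} For every~$\xi$, the support of the column of~$T$ at~$\xi$ is well ordered by~$<_\xi$.
\item \label{Blocks-row} Every nonempty subset of $\{\, y \mid S^-_{z,y} \neq 0 \text{ or } S^+_{z,y} \neq 0 \,\}$ has a largest element.
\item \label{Blocks-prod} $(ST)^\pm_{z,x} = \sum_y S^\pm_{z,y} \, T^\pm_{y,x}$, and only finitely many terms are nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{Blocks-col}) A strictly decreasing sequence in the column would be confined, by~(O3), and would have no subsequence that satisfies~\eqref{Good}.

(\ref{Blocks-row}) A strictly increasing sequence $y_n$ would give a confined sequence in $\supp S$, with labels $g_n \in G_{z,y_n}$. By~\eqref{GoodReal}, there are $m < n$ with $g_m y_n \le z = g_m y_m$. This contradicts $y_m < y_n$.

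(\ref{Blocks-prod}) By (\ref{Blocks-col}) and~(O3), the set of $y$ with $T^\pm_{y,x} \neq 0$ is well ordered. Together with~(\ref{Blocks-row}), this implies that the sum is finite. The formula is obtained by grouping the terms in the definition of~$ST$ according to the value of~$bx$.
\end{proof}

\begin{defn}
We say $T \in \Adm$ is \emph{matched at~$x$} if $(T^-_{y,x}, T^+_{y,x})$ matches for every $y \in \R$. Let
\begin{itemize}
\item $\Mat$ be the set of $T \in \Adm$ that are matched at all sufficiently large~$x$, and
\item $\Nul$ be the set of $T \in \Adm$ whose column at~$\xi$ is $0$ for all sufficiently large~$\xi$.
\end{itemize}
\end{defn}

\begin{lem} \label{Germs}
$\Mat$ is a subring of~$\Adm$, $\Nul$ is a two-sided ideal of~$\Mat$, and $R$ embeds in $\Mat/\Nul$.
\end{lem}

\begin{proof}
By Lemma~\ref{Proper}, the targets of the arrows in the support of an admissible series tend to~$+\infty$ as their sources do. So the first two assertions follow from Lemmas \ref{MatchOps} and~\ref{Blocks}(\ref{Blocks-prod}). An element of~$R$ is matched at every point, and belongs to~$\Nul$ only if it is~$0$.
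\end{proof}

If the column of $T \in \Adm$ at~$\xi$ is nonzero, then Lemma~\ref{Blocks}(\ref{Blocks-col}) allows us to define its \emph{leading label} $p(\xi)$ to be the $<_\xi$-least $g$ with $T(g,\xi) \neq 0$.

\begin{lem} \label{Stable}
Let $T \in \Adm$, and let $\xi_n \to \xi$. Assume that
\begin{itemize}
\item the columns of~$T$ at the points~$\xi_n$ are nonzero,
\item the points $p(\xi_n)\,\xi_n$ are bounded above, and
\item for each~$n$, the coefficient $T\bigl(p(\xi_n),\cdot\bigr)$ is constant on the closed interval between $\xi_n$ and~$\xi$.
\end{itemize}
Then the column at~$\xi$ is nonzero, and $p(\xi_n) = p(\xi)$ for infinitely many~$n$.
\end{lem}

\begin{proof}
Let $g_n = p(\xi_n)$. Pass to a subsequence along which $\xi_n$ is monotone and \eqref{Good} holds. For $m < n$, we have $T(g_m,\xi_n) \neq 0$ and $g_m \le_{\xi_n} g_n$, so $g_m = g_n$. Call this common value~$g$. Then $T(g,\xi) \neq 0$, so $p(\xi)$ is defined and $p(\xi) \le_\xi g$. For large~$n$, local constancy gives $T\bigl(p(\xi),\xi_n\bigr) \neq 0$ and $p(\xi) \le_{\xi_n} g$. Since $g = p(\xi_n)$, we conclude that $p(\xi) = g$.
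\end{proof}

\begin{prop} \label{Leading}
Suppose $T \in \Adm$ is matched at every $x > c$, and $T \notin \Nul$. Then:
\begin{enumerate}
\item At every point over $(c,\infty)$, the column of~$T$ is nonzero and $p$ is locally constant.
\item The formula $f(x) = p(x^-)\,x = p(x^+)\,x$ defines a continuous, strictly increasing function on $(c,\infty)$, and $f(x) \to \infty$ as $x \to \infty$.
\end{enumerate}
\end{prop}

\begin{proof}
For $x > c$, Lemma~\ref{MatchOps} tells us that $T^-_{y,x} = 0$ if and only if $T^+_{y,x} = 0$. So the two columns over~$x$ are either both zero or both nonzero. Let $\Omega$ be the set of $x > c$ at which they are nonzero. For $x \in \Omega$, we see from~(O3) that $p(x^\pm)\,x$ is the least~$y$ with $T^\pm_{y,x} \neq 0$. Therefore $f$ is well defined on~$\Omega$. The set $\Omega$ is open, because the coefficients are locally constant, and it is unbounded above, because $T \notin \Nul$.

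\smallskip
\emph{Step 1. If $x \in \Omega$, then $p$ is locally constant at~$x^-$.}
Suppose $\xi_n \to x^-$, and $g_n = p(\xi_n)$ is never equal to $p(x^-)$. For large~$n$, we have $T\bigl(p(x^-),\xi_n\bigr) \neq 0$, so $g_n \xi_n \le p(x^-)\,\xi_n < f(x)^-$. Thus, we may pass to a subsequence that satisfies~\eqref{GoodReal}. Letting $n \to \infty$ there gives $g_m x \le f(x)$ for every~$m$.

Since $J(T)$ is thin, there is some $\epsilon > 0$, such that $J(T)$ contains no pair $(t,y)$ with $x - \epsilon < t < x$ and $y \le f(x)$. Hence $T(g_m,\cdot)$ has no jumps in $(x-\epsilon,x)$, so it is constant on $[\xi_m,x^-]$ when $m$ is large. This contradicts Lemma~\ref{Stable}.

\smallskip
\emph{Step 2. If $x_1 \in \Omega$, then $(c,x_1) \subseteq \Omega$, and $p$ is locally constant at every point over $(c,x_1)$.}
Let $(x,x_1)$ be the largest subinterval of~$\Omega$ with right endpoint~$x_1$ over which $p$ is locally constant. By Step~1, we have $x < x_1$. Suppose $x > c$.

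On each side of any point of $(x,x_1)$, the function~$f$ agrees with an element of~$G$, including at the point itself. So $f$ is continuous and strictly increasing on $(x,x_1)$. Let $y$ be its infimum on this interval, which is finite by Lemma~\ref{Proper}. Since $J(T)$ is thin, there is some $\epsilon > 0$, such that
\begin{equation} \label{NoJump}
\text{$J(T)$ contains no pair $(t,y')$ with $t \ge x$ and $y < y' < y + \epsilon$.}
\end{equation}

Let $\xi$ lie over a point $t \in (x,x_1)$ with $f(t) < y + \epsilon$, and let $g = p(\xi)$. We claim that $gx \ge y$. If not, then $s = g^{-1}y$ is in $(x,t)$. By~\eqref{NoJump}, the coefficient $T(g,\cdot)$ has no jumps in $(s,t]$, so $T(g,s^+) \neq 0$. Then $f(s) \le gs = y$, which is impossible, because $f > y$ on $(x,x_1)$. This proves the claim.

Thus $g$ maps $(x,t]$ into $(y,y+\epsilon)$, so \eqref{NoJump} shows that $T(g,\cdot)$ is constant on $[x^+,\xi]$. Therefore, Lemma~\ref{Stable} applies to a tail of every sequence $\xi_n \to x^+$. It tells us that $x \in \Omega$ and that $p$ is locally constant at~$x^+$. By Step~1, $p$ is also constant on an interval that ends at~$x^-$. This contradicts the maximality of $(x,x_1)$.

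\smallskip
Since $x_1$ can be arbitrarily large, Step~2 proves~(1). As above, it follows that $f$ is continuous and strictly increasing. It is unbounded, by Lemma~\ref{Proper}.
\end{proof}

\section{Proof of Theorem~\ref{Main}} \label{MainPfSect}

\begin{prop} \label{Inverse}
If $T \in \Mat$ and $T \notin \Nul$, then there exists $U \in \Mat$, such that $UT - 1 \in \Nul$. Furthermore, if all labels in $\supp T$ belong to a subgroup~$H$, then the same is true of $\supp U$.
\end{prop}

\begin{proof}
Choose $c$ so that $T$ is matched at every $x > c - 1$, and let $p$ and~$f$ be as in Proposition~\ref{Leading}. Extend $f$ by letting $f(x^\pm) = f(x)^\pm$. Then $f(\xi) = p(\xi)\,\xi$, and $f$ is an order isomorphism from $\{\, \xi \ge c^+ \}$ onto $\{\, \eta \ge f(c)^+ \}$.

\smallskip
\emph{Step 1. We construct $U$ in~$\Adm$.}
Define a series~$Q$ by
$$ Q\bigl( p(\xi)^{-1}, f(\xi) \bigr) = T\bigl( p(\xi), \xi \bigr)^{-1} \quad \text{for $\xi \ge c^+$,} $$
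and let all other values of~$Q$ be~$0$. Its coefficients are locally constant. The arrow in the displayed formula has target~$\xi$, and the functions $p(\xi)$ and $T\bigl(p(\xi),\xi\bigr)$ have only finitely many values and jumps on any bounded subset of $\{\, \xi \ge c^+\}$. So a confined sequence in $\supp Q$ has only finitely many labels, and a confined sequence in $J(Q)$ has only finitely many distinct terms. Hence $Q \in \Adm$.

Let $N = 1_c - QT\,1_c$. We claim that $N$ is supported on positive arrows. Let $\xi \ge c^+$, and suppose $T(b,\xi) \neq 0$. Then $p(\xi) \le_\xi b$, so $b\xi = f(\eta)$ for a unique $\eta \ge \xi$. This term of~$T$ contributes to $QT$ only at the arrow $\bigl( p(\eta)^{-1} b, \xi \bigr)$, whose target is~$\eta$.
\begin{itemize}
\item If $\eta > \xi$, then this arrow is positive, by~(O3).
\item If $\eta = \xi$ and $b \neq p(\xi)$, then it is positive, by~(O1).
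\item If $b = p(\xi)$, then the arrow is $(e,\xi)$, and the contribution is~$1$.
\end{itemize}
This proves the claim. By Proposition~\ref{Ring}, we may let $U = (1-N)^{-1} Q \in \Adm$. Since $N = N\,1_c$, we have
\begin{equation} \label{LeftInv}
UT\,1_c = (1-N)^{-1}(1_c - N) = 1_c .
\end{equation}
So $UT - 1 \in \Nul$. If the labels of~$T$ are in~$H$, then so are those of $Q$, $N$, and~$U$.

\smallskip
\emph{Step 2. $U$ is matched at every $y > f(c)$.}
Suppose there are $z \in \R$ and $y > f(c)$, such that $(U^-_{z,y}, U^+_{z,y})$ does not match. By Lemma~\ref{Blocks}(\ref{Blocks-row}), we may assume $y$ is as large as possible for this~$z$. Write $y = f(x)$, with $x > c$. Then $T^\pm_{y,x} \neq 0$, and $T^\pm_{y',x} = 0$ for $y' < y$. So \eqref{LeftInv} and Lemma~\ref{Blocks}(\ref{Blocks-prod}) give
$$ U^\pm_{z,y} = \Bigl( \delta_{z,x} - \sum_{y' > y} U^\pm_{z,y'} \, T^\pm_{y',x} \Bigr) \bigl( T^\pm_{y,x} \bigr)^{-1} , $$
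where $\delta_{z,x}$ is $1$ if $z = x$, and is $0$ otherwise. The sum is finite, and every pair on the right-hand side matches. By Lemma~\ref{MatchOps}, the pair on the left-hand side also matches. This is a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main}]
By Lemma~\ref{Germs}, the ring $\Mat/\Nul$ contains~$R$. By Proposition~\ref{Inverse}, each of its nonzero elements has a left inverse, so it is a division ring. Let $D$ be the division subring generated by~$R$.

Let $H$ be a subgroup of~$G$. By the last assertion of Proposition~\ref{Inverse}, the elements of $\Mat/\Nul$ that have a representative with all labels in~$H$ form a division subring. It contains~$R_H$, so it contains~$D_H$. Now suppose $\sum_i d_i u_i = 0$, where $d_i \in D_H$, $0 \neq u_i \in R_{g_i}$, and the cosets $Hg_i$ are distinct. Represent $d_i$ by a series~$T_i$ with labels in~$H$. The series $T_i u_i$ have their labels in disjoint sets, and their sum is in~$\Nul$. So each of them is in~$\Nul$, which means that every $d_i$ is~$0$. Therefore $D$ is a Linnell division ring.
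\end{proof}

\section{Proofs of Corollaries \ref{Analytic} and~\ref{Kernel}} \label{CorPfSect}

\begin{proof}[\bf Proof of Corollary~\ref{Analytic}]
Let $g \in G$. Any bounded interval is covered by finitely many compact intervals on which $gx - x$ is real-analytic. On each of these, the function either vanishes identically or has only finitely many zeros. So $G$ is tame, and Theorem~\ref{Main} applies. The final assertion is true for matrices over any division ring.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{Kernel}]
We first find a division ring~$E$ that is generated by $K[N]$, such that every automorphism of~$N$ extends to~$E$. If $N$ has a locally invariant order, then it is diffuse \cite[Prop.~6.2]{LM}, so $K[N]$ has no zero divisors \cite{Bowditch}. If $N$ is also amenable, then $K[N]$ is an Ore domain \cite{Tamari}, and we let $E$ be its ring of fractions. In the other two cases, $K[N]$ has a Hughes-free division ring~$E$, by Theorem~\ref{MN} or by~\cite{JLA}, and automorphisms extend by Theorem~\ref{HughesThm}.

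The extensions are unique, so conjugation defines a homomorphism $\alpha \colon \Gamma \to \Aut E$, and $\alpha_n$ is conjugation by~$n$, for $n \in N$. Therefore, the rule
$$ (d \otimes g)(d' \otimes g') = d \, \alpha_g(d') \otimes gg' $$
makes $E \otimes_{K[N]} K[\Gamma]$ into a crossed product $E * (\Gamma/N)$. It contains $K[\Gamma]$, because $K[\Gamma]$ is free over $K[N]$. Now apply Theorem~\ref{Main}.
\end{proof}

\begin{rems} \label{FinalRems} \
\begin{enumerate}
\item Tameness was used only to prove Lemma~\ref{Orders}. So Theorem~\ref{Main} holds for any action of a group on~$\R$ by increasing homeomorphisms, faithful or not, that admits orders satisfying (O1)--(O4).
\item These conditions force the stabilizer of each point to be bi-orderable. For a general action, the order need not converge as we approach a fixed point, and the stabilizer need not be locally indicable. Then Hughes's theorem is not available to compare the two sides, and we do not know a replacement.
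\item For $R = \mathbb{C}[G]$, we have not shown that $D$ is isomorphic to the division closure of~$R$ in the algebra of operators affiliated to the group von Neumann algebra. Thus, we do not prove the strong Atiyah conjecture for tame groups.
\end{enumerate}
\end{rems}

\end{document}
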